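\documentclass[10pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}

\newtheorem{prop}{Proposition}[section]
\newtheorem{theo}[prop]{Theorem}
\newtheorem{lem}[prop]{Lemma}
\newtheorem{cor}[prop]{Corollary}
\newtheorem{rem}[prop]{Remark}
\newtheorem{defi}[prop]{Definition}
\newtheorem{q}[prop]{Question}

\def\p{\partial}
\def\cH{\mathcal H}
\def\cE{\mathcal E}
\def\R{\mathbb R}
\def\Ex{\mathbb E}

\begin{document}

\title{Flat comparison triangles in the space of K\"ahler metrics}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\section{Introduction and Main results}

This paper is about geodesic triangles in the space of K\"ahler
potentials of a fixed K\"ahler class. Calabi and Chen \cite{CC} proved
that, for Mabuchi's $L^2$ distance, such a triangle is at least as thin
as the Euclidean triangle with the same side lengths. We show that one
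triangle in a linear space of functions is a comparison triangle for all
the $L^p$ distances at once, and indeed for every convex weight. Each of
its sides reproduces the whole distribution of the velocity of the
corresponding geodesic. The proof rests on a new positivity property of
the Monge--Amp\`ere energy. Our second result determines, up to closure,
which distributions occur as the sides of a closed polygon. The answer is
the same for every compact K\"ahler manifold.

\subsection{Spectral measures and comparison triangles}

Let $(V,\omega)$ be a compact connected K\"ahler manifold of dimension
$n$, scaled so that $\int_V\omega^n=1$. Write $dd^c=i\p\bar\p$ and
\[
\cH=\{u\in C^\infty(V):\ \omega_u=\omega+dd^cu>0\}.
\]
For $1\le p<\infty$, the norms $(\int_V|f|^p\omega_u^n)^{1/p}$ define a
path length distance $d_p$ on $\cH$ \cite{Ch,Da15}. Darvas
\cite{Da15,Da17} identified the completion with the finite energy class
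$\cE^p\subset\cE^1$. Two points of $\cE^1$ are joined by a distinguished
plurisubharmonic geodesic, which is Chen's geodesic when the end points
are in $\cH$. The word ``geodesic'' always refers to this curve.

For a geodesic $v_t$ and a point $u$, the theorem of Calabi and Chen reads
\begin{equation}\label{eq:cc}
d_2(u,v_t)^2\le(1-t)\,d_2(u,v_0)^2+t\,d_2(u,v_1)^2-t(1-t)\,d_2(v_0,v_1)^2 .
\end{equation}
It was extended to $\cE^2$ in \cite{Da17}. The convexity of $d_p$ along
pairs of geodesics is due to Berman--Darvas--Lu \cite{BDL} for $p=1$ and
to Chen--Cheng \cite{ChCh} in general. Lempert \cite{Le1} extended it to
rearrangement invariant convex Lagrangians. Darvas and Lu \cite{DL}
proved analogues of (\ref{eq:cc}) for $p>1$, modelled on the inequalities
of Clarkson and Ball--Carlen--Lieb, and Gupta \cite{Gu} carried these
over to big classes.

All these distances are moments of one measure.

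\begin{defi}
The spectral measure of $u,v\in\cE^1$ is the probability measure
$\mu_{u,v}$ on $\R$ such that
\begin{equation}\label{eq:mu}
d_1(u+\tau,v)=\int_\R|\lambda-\tau|\,d\mu_{u,v}(\lambda)
\qquad\text{for all }\tau\in\R .
\end{equation}
\end{defi}

Differentiating twice in $\tau$ shows that $\mu_{u,v}$ is unique. For
$u,v\in\cH$ it is Berndtsson's measure \cite{Bn}, the law under
$\omega_u^n$ of the initial velocity of the geodesic from $u$ to $v$.
Lempert \cite{Le2} has studied this invariant for singular potentials, in
the form of a decreasing function. In Lemma \ref{lem:mu} we check that
$\mu_{u,v}$ always exists and that
$d_p(u,v)^p=\int|\lambda|^pd\mu_{u,v}$ on $\cE^p$.

We regard $(0,1)$ with Lebesgue measure as a probability space. Our main
result is the following.

\begin{theo}\label{th:main}
For any $u_0,u_1,u_2\in\cE^1$ there are $\xi_0,\xi_1,\xi_2\in L^1(0,1)$
with the following properties. To the point $A$ at time $t$ on the
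geodesic from $u_i$ to $u_j$, associate $\bar A=(1-t)\xi_i+t\xi_j$.
\begin{enumerate}
\item If $A$ and $B$ lie on the same side of the triangle, then
$\mu_{A,B}$ is the law of $\bar B-\bar A$.
\item For any two points $A,B$ of the triangle and any convex function
$\chi:\R\to\R$,
\[
\int_\R\chi\,d\mu_{A,B}\le\int_0^1\chi(\bar B-\bar A).
\]
\item For every $p\ge1$ such that the vertices belong to $\cE^p$, the
functions $\xi_i$ belong to $L^p$ and
$d_p(A,B)\le\|\bar A-\bar B\|_{L^p}$. Equality holds when $A$ and $B$ lie
on the same side.
\end{enumerate}
\end{theo}

The case $p=2$ of part 3 is (\ref{eq:cc}). The inequalities of
\cite{DL} and the convexity of $d_p$ also follow, since they hold in
$L^p$. Those results come from comparing a triangle with a triangle in
one tangent space, which reproduces two sides and in general shortens the
third. Here all three sides are reproduced. To our knowledge, part 1 is
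new even for the three vertices alone, and even for smooth potentials.

The functions $\xi_i$ come from a canonical construction. Let $E$ be the
Monge--Amp\`ere energy, and let $P(u_0,\dots,u_k)$ be the largest
$\omega$-plurisubharmonic ($\omega$-psh) function below all the $u_i$.

\begin{theo}\label{th:joint}
For any $u_0,u_1,u_2\in\cE^1$ there are $\xi_0,\xi_1,\xi_2\in L^1(0,1)$,
with $\xi_0$ constant, such that for all $a\in\R^3$
\begin{equation}\label{eq:joint}
E\big(P(u_0+a_0,u_1+a_1,u_2+a_2)\big)
=\int_0^1\min(\xi_0+a_0,\xi_1+a_1,\xi_2+a_2).
\end{equation}
The joint law of $(\xi_1-\xi_0,\xi_2-\xi_0)$ is uniquely determined.
\end{theo}

The analogous statement for four potentials is false
(Remark \ref{rem:four}). Theorem \ref{th:main} is also false for the
spaces of Hermitian forms, the usual finite dimensional models of $\cH$
(Remark \ref{rem:matrix}).

\subsection{The sides of a closed polygon}

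In a symmetric space of non-compact type, a segment has a vector valued
length. The lengths which occur in closed polygons are the same as those
which occur in the tangent space \cite{Kl,KLM}. For Hermitian forms they
are described by Horn's inequalities. In $\cH$, the vector valued length
is replaced by the spectral measure, and the corresponding problem has a
commutative answer.

Following \cite{WW}, call probability measures $\mu_1,\dots,\mu_m$ on
$\R$ \emph{jointly mixable} if they are the laws of random variables
$\lambda_1,\dots,\lambda_m$ with $\lambda_1+\dots+\lambda_m=0$.

\begin{theo}\label{th:polygon}
Let $m\ge3$.
\begin{enumerate}
\item If $u_0,u_1,\dots,u_m=u_0$ belong to $\cE^1$, then
$\mu_{u_0,u_1},\dots,\mu_{u_{m-1},u_m}$ are jointly mixable.
\item The weak closure of the set of $m$-tuples obtained in this way from
polygons with vertices in $\cH$ is the set of all jointly mixable
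$m$-tuples.
\end{enumerate}
\end{theo}

Writing $\xi_2-\xi_0=(\xi_1-\xi_0)+(\xi_2-\xi_1)$ in Theorem
\ref{th:main}, we obtain at once:

\begin{cor}\label{cor:sub}
Let $\psi:\R\to[0,\infty]$ be a Borel function with
$\psi(x+y)\le\psi(x)+\psi(y)$. Then for all $u,v,w\in\cE^1$,
\[
\int\psi\,d\mu_{u,w}\le\int\psi\,d\mu_{u,v}+\int\psi\,d\mu_{v,w}.
\]
\end{cor}

For even weights which are concave and increasing on $(0,\infty)$, this
is the triangle inequality of \cite{Da24}. The corollary needs neither
concavity nor monotonicity. Constant potentials show that subadditivity
is necessary.

Reshetnyak's majorization theorem suggests a question which we leave open.

\begin{q}
Does every closed geodesic polygon in $\cE^1$ have a comparison polygon
in $L^1(0,1)$ satisfying both parts 1 and 2 of Theorem \ref{th:main}?
\end{q}

\section{Three potentials have a joint distribution}

In this section we prove Theorem \ref{th:joint}. The main point is that
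the left side of (\ref{eq:joint}) has a non-negative mixed third
derivative. Throughout, $\p_i=\p/\p a_i$. The symbols $\Pr$ and $\Ex$
denote probability and expectation.

\subsection{Energy, envelopes and geodesics}

For a bounded $\omega$-psh function $u$,
\[
E(u)=\frac1{n+1}\sum_{j=0}^n\int_Vu\;\omega_u^j\wedge\omega^{n-j}.
\]
One extends $E$ by decreasing limits, and $\cE^1=\{E>-\infty\}$. For an
upper semicontinuous function $f$, let $P(f)$ be the largest $\omega$-psh
function below $f$. Thus $P(u_0,\dots,u_k)=P(\min_iu_i)$. A subgeodesic is
a curve $\gamma_t$, $0<t<1$, such that $\gamma_{{\rm Re}\,z}(x)$ is
$\omega$-psh in $(x,z)$. The geodesic from $u$ to $v$ is the supremum of
the subgeodesics whose limits at $0$ and $1$ are at most $u$ and $v$. We
use the following known results.

\medskip
\noindent{\bf Theorem A.} {\it
\begin{enumerate}
\item {\rm\cite{BEGZ,BK}} The energy is non-decreasing, concave and
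continuous along decreasing sequences, and $E(u+c)=E(u)+c$. Every
$\omega$-psh function is a decreasing limit of elements of $\cH$.
\item {\rm\cite{BB,BBGZ}} For bounded $\omega$-psh functions,
$E(v)-E(u)\le\int_V(v-u)\,\omega_u^n$. For continuous $f$, the measure
$\omega_{P(f)}^n$ is carried by $\{P(f)=f\}$. Hence, for continuous $f,g$,
\begin{equation}\label{eq:orth}
\int_Vg\,\omega^n_{P(f+g)}\le E(P(f+g))-E(P(f))\le\int_Vg\,\omega^n_{P(f)}.
\end{equation}
\item {\rm\cite{Da15,Da17,DDL1}} If $u,v\in\cE^1$, then $P(u,v)\in\cE^1$ and
\begin{equation}\label{eq:d1}
d_1(u,v)=E(u)+E(v)-2E(P(u,v)).
\end{equation}
If moreover $v\le v'\in\cE^1$, then
\begin{equation}\label{eq:contr}
E(P(u,v'))-E(P(u,v))\le E(v')-E(v).
\end{equation}
\item {\rm\cite{Da15,Da17}} A geodesic with end points in $\cE^p$ stays in
$\cE^p$, and $E$ is affine along it.
\item {\rm\cite{Ch,Da15}} If $\gamma_t$ is the geodesic from $u\in\cH$ to
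$v\in\cH$, then $d_p(u,v)^p=\int_V|\dot\gamma_0|^p\omega_u^n$. If
$u_k\in\cH$ decreases to $u\in\cE^p$, then $d_p(u_k,u)\to0$.
\end{enumerate}}

We record two consequences. The curve $P(u,v-\tau)+t\tau$ is a
subgeodesic, so the geodesic $\gamma_t$ from $u$ to $v$ satisfies
\begin{equation}\label{eq:sub}
\gamma_t\ge P(u,v-\tau)+t\tau\qquad(\tau\in\R).
\end{equation}
Secondly, for $u,v\in\cE^1$,
\begin{equation}\label{eq:lim}
\lim_{c\to+\infty}E(P(u,v+c))=E(u).
\end{equation}
Indeed, take $v'\in\cH$ with $v'\ge v$. For large $c$ we have
$P(u,v'+c)=u$. Then (\ref{eq:contr}) gives
$0\le E(u)-E(P(u,v+c))\le E(v')-E(v)$, and the last term can be made
arbitrarily small.

\subsection{An approximate envelope lemma}

Fix $f_0,f_1,f_2\in C^\infty(V)$. For $\beta>0$ and $a\in\R^3$, consider
the equation
\begin{equation}\label{eq:beta}
\omega_\varphi^n=\sum_{j=0}^2e^{\beta(\varphi-f_j-a_j)}\,\omega^n .
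\end{equation}
The right side is $e^{\beta\varphi}$ times a smooth volume form. By the
theorem of Aubin and Yau \cite{Au,Yau}, there is a unique solution
$\varphi=\varphi_{\beta,a}\in\cH$. The linearized operator $\Delta-\beta$
is invertible, so the solution depends smoothly on $a$. Put
\[
F_\beta(a)=E(\varphi_{\beta,a}).
\]
This way of approximating envelopes is due to Berman \cite{Be}; see also
\cite{GLZ}. We include a proof of the convergence that we need.

\begin{lem}\label{lem:approx}
Let $g=\min_j(f_j+a_j)$. Then $F_\beta(a)\to E(P(g))$ as $\beta\to\infty$.
\end{lem}

\begin{proof}
At a maximum point of $\varphi-f_j$ we have
$0<\omega_\varphi\le\omega+dd^cf_j$. Thus
$e^{\beta(\varphi-f_j-a_j)}\le C$ at that point, and hence everywhere,
with $C$ independent of $\beta$. It follows that
$\varphi\le P(g)+\beta^{-1}\log C$, so $\limsup F_\beta(a)\le E(P(g))$.

Next let $\psi\in\cH$ satisfy $\psi\le g$. At a minimum point of
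$\varphi-\psi$ we have $\omega_\varphi\ge\omega_\psi$, and so
\[
0<\min_V\frac{\omega_\psi^n}{\omega^n}\le3e^{\beta(\varphi-g)}
\le3e^{\beta(\varphi-\psi)}.
\]
Thus $\varphi\ge\psi-C_\psi/\beta$ on $V$, and
$\liminf F_\beta(a)\ge E(\psi)$. Choose $\psi_k\in\cH$ decreasing to
$P(g)$, and let $\epsilon>0$. Dini's theorem, applied to
$\max(\psi_k-g,0)$, gives $\psi_k-\epsilon\le g$ for large $k$. Since
$E(\psi_k-\epsilon)\ge E(P(g))-\epsilon$, the lemma follows.
\end{proof}

\subsection{The mixed third derivative of the energy is non-negative}

We begin with an integration by parts.

\begin{lem}\label{lem:parts}
Let $n\ge2$ and let $\Theta$ be a smooth closed real $(n-2,n-2)$-form. If
$x,y,z$ are smooth real functions with $x+y+z=1$, then
\begin{align*}
\int_Vz\,dd^cx\wedge dd^cy\wedge\Theta
={}&-\int_V\big[\,yz\,(dd^cx)^2+zx\,(dd^cy)^2+xy\,(dd^cz)^2\big]\wedge\Theta\\
&+2\int_VW(x,y)\wedge\Theta,
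\end{align*}
where $W(x,y)=i\p x\wedge\bar\p x\wedge i\p y\wedge\bar\p y$.
\end{lem}

\begin{proof}
Put $A=y\,dd^cx-x\,dd^cy$. Since $z=1-x-y$, the expression in square
brackets equals
\[
y\,(dd^cx)^2+x\,(dd^cy)^2-A^2 .
\]
By Stokes' theorem, $\int_Vf\,dd^cg\wedge dd^ch\wedge\Theta$ is symmetric
in $f,g,h$ and vanishes for $f=1$. Hence
\begin{align*}
\int_V\big[y\,(dd^cx)^2+x\,(dd^cy)^2\big]\wedge\Theta
&=\int_V(x+y)\,dd^cx\wedge dd^cy\wedge\Theta\\
&=-\int_Vz\,dd^cx\wedge dd^cy\wedge\Theta .
\end{align*}
It remains to show that $\int_VA^2\wedge\Theta=-2\int_VW(x,y)\wedge\Theta$.

Let $\alpha=y\,\p x-x\,\p y$. Then
\[
-i\bar\p\alpha=A+B,\qquad B=i\p x\wedge\bar\p y-i\p y\wedge\bar\p x .
\]
Here $A$ is real and $B$ is purely imaginary. The $(2,2)$ part of
$(d\alpha)^2$ is $(\bar\p\alpha)^2$, so Stokes' theorem gives
$\int_V(A+B)^2\wedge\Theta=0$. Its real part is
$\int_V(A^2+B^2)\wedge\Theta=0$. Finally,
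\[
B^2=-2\,(i\p x\wedge\bar\p y)\wedge(i\p y\wedge\bar\p x)=2W(x,y).\qedhere
\]
\end{proof}

We return to the solution $\varphi$ of (\ref{eq:beta}). For a real
function $h$, let $\Delta h$ be the sum of the eigenvalues of $dd^ch$
with respect to $\omega_\varphi$, and let $|dd^ch|^2$ be the sum of their
squares. Then
\begin{equation}\label{eq:sigma2}
n(n-1)\,(dd^ch)^2\wedge\omega_\varphi^{n-2}
=\big((\Delta h)^2-|dd^ch|^2\big)\,\omega_\varphi^n .
\end{equation}
When $n=1$, every term with the factor $n(n-1)$ is read as zero. Set
\[
h_i=\p_i\varphi,\qquad
p_i=\frac{e^{-\beta(f_i+a_i)}}{\sum_je^{-\beta(f_j+a_j)}},\qquad
q_i=\prod_{j\ne i}h_j .
\]
Differentiating the logarithm of (\ref{eq:beta}) gives
\begin{equation}\label{eq:lin}
\Delta h_i=\beta(h_i-p_i).
\end{equation}
Since $0<p_i<1$ and $\sum p_i=1$, the maximum principle yields
\begin{equation}\label{eq:simplex}
0\le h_i\le1,\qquad h_0+h_1+h_2=1 .
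\end{equation}

\begin{lem}\label{lem:key}
For every $\beta>0$ and $a\in\R^3$,
\begin{align*}
\p_0\p_1\p_2F_\beta
={}&\sum_{i=0}^2\int_Vq_i\,\Big(|dd^ch_i|^2+\beta^2p_i(1-p_i)\Big)\,\omega_\varphi^n\\
&+2n(n-1)\int_VW(h_1,h_2)\wedge\omega_\varphi^{n-2}.
\end{align*}
In particular, $\p_0\p_1\p_2F_\beta\ge0$.
\end{lem}

\begin{proof}
On $\cH\times\R^3$ define
\[
J(\psi,a)=E(\psi)-\frac1\beta\sum_j\int_Ve^{\beta(\psi-f_j-a_j)}\omega^n,
\]
and let $\Gamma(a)=(\varphi_{\beta,a},a)$. Integrating (\ref{eq:beta})
gives $J\circ\Gamma=F_\beta-1/\beta$. Equation (\ref{eq:beta}) also says
that $DJ_{\Gamma(a)}$ annihilates every vector of the form $(k,0)$, with
$k\in C^\infty(V)$. Differentiating this in $a_i$, we get
$D^2J_{\Gamma(a)}(\p_i\Gamma,(k,0))=0$. All the second and third
derivatives of $\Gamma$ have the form $(k,0)$. The chain rule therefore
reduces to
\[
\p_0\p_1\p_2F_\beta=D^3J_{\Gamma(a)}(\p_0\Gamma,\p_1\Gamma,\p_2\Gamma).
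\]
The contribution of $E$ to the right side is
\[
T=n(n-1)\int_Vh_0\,dd^ch_1\wedge dd^ch_2\wedge\omega_\varphi^{n-2}.
\]
Since $e^{\beta(\varphi-f_j-a_j)}\omega^n=p_j\,\omega_\varphi^n$, we obtain
\begin{align*}
\p_0\p_1\p_2F_\beta
&=T-\beta^2\sum_j\int_Vp_j\prod_{i=0}^2(h_i-\delta_{ij})\;\omega_\varphi^n\\
&=T+\beta^2\sum_i\int_Vq_i\,p_i(1-h_i)\,\omega_\varphi^n .
\end{align*}
Apply Lemma \ref{lem:parts} with $(x,y,z)=(h_1,h_2,h_0)$ and
$\Theta=\omega_\varphi^{n-2}$. By (\ref{eq:sigma2}) and (\ref{eq:lin}),
\begin{align*}
T={}&\sum_i\int_Vq_i\Big(|dd^ch_i|^2-\beta^2(h_i-p_i)^2\Big)\omega_\varphi^n\\
&+2n(n-1)\int_VW(h_1,h_2)\wedge\omega_\varphi^{n-2}.
\end{align*}
This also holds for $n=1$, where both sides vanish. Now
\[
p_i(1-h_i)-(h_i-p_i)^2=p_i(1-p_i)+h_i(p_i-h_i),
\]
and by (\ref{eq:simplex})
\[
\sum_iq_ih_i(p_i-h_i)=h_0h_1h_2\sum_i(p_i-h_i)=0 .
\]
This proves the formula. All its terms are non-negative, because
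$q_i\ge0$ and $W(h_1,h_2)$ is a product of semipositive $(1,1)$-forms.
\end{proof}

By (\ref{eq:simplex}), the functions $F_\beta$ are $1$-Lipschitz for the
sup norm on $\R^3$. The convergence in Lemma \ref{lem:approx} is thus
locally uniform in $a$, and we conclude:

\begin{prop}\label{prop:third}
For $f_0,f_1,f_2\in C^\infty(V)$, in the sense of distributions on $\R^3$,
\[
\p_0\p_1\p_2\;E\big(P(\min_j(f_j+a_j))\big)\ge0 .
\]
\end{prop}

\subsection{Proof of Theorem \ref{th:joint}}

The next lemma is a form of the Williams--Daly--Zachary theorem of
discrete choice theory (cf.\ \cite{McF}). We prove it without smoothness
assumptions.

\begin{lem}\label{lem:wdz}
Let $F:\R^3\to\R$ be concave, and suppose that
\begin{enumerate}
\item $F(a_0+c,a_1+c,a_2+c)=F(a)+c$ for all $c\in\R$;
\item for each $i$, $F(a)-a_i$ tends to a finite limit $e_i$ as
$\min_{j\ne i}(a_j-a_i)\to+\infty$;
\item $\p_0\p_1\p_2F\ge0$ in the sense of distributions.
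\end{enumerate}
Then there are integrable random variables $X,Y$ such that
\begin{equation}\label{eq:wdz}
F(a)=e_0+\Ex\min(a_0,X+a_1,Y+a_2).
\end{equation}
Their joint law is determined by $F$.
\end{lem}

\begin{proof}
Put $G(s,t)=F(0,-s,-t)-e_0$, so that
$F(a)=e_0+a_0+G(a_0-a_1,a_0-a_2)$. Put $S=1+G_s+G_t$. By the third
hypothesis, $\nu=S_{st}$ is a positive measure on $\R^2$.

Assume first that $F$ is smooth. Then $S(s,t)=(\p_0F)(0,-s,-t)$, and by
concavity
\[
F(1,-s,-t)-F(0,-s,-t)\le S(s,t)\le F(0,-s,-t)-F(-1,-s,-t).
\]
The second hypothesis shows that $S\to0$ when one variable tends to
$+\infty$ and the other is fixed. It also shows that $S\to1$ and $G\to0$
when both variables tend to $-\infty$. In the identity
\[
\nu\big((s,s']\times(t,t']\big)=S(s,t)-S(s',t)-S(s,t')+S(s',t'),
\]
let $s'\to\infty$ and then $t'\to\infty$. We find that
$S(s,t)=\nu((s,\infty)\times(t,\infty))$, so $\nu$ is a probability
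measure. Let $(X,Y)$ have law $\nu$. Then
\begin{align*}
G(s,t)&=\int_0^\infty\big(S(s-r,t-r)-1\big)\,dr\\
&=-\int_0^\infty\Pr\big(\min(X-s,Y-t)\le-r\big)\,dr
=\Ex\min(0,X-s,Y-t).
\end{align*}
This is (\ref{eq:wdz}), and it shows that the negative parts of $X$ and
$Y$ are integrable. Letting $a_0,a_2\to+\infty$ gives $\Ex X=e_1-e_0$ by
monotone convergence. So $X$ is integrable, and likewise $Y$.

In general, convolve $G$ with an even, smooth, compactly supported
probability density $\rho$ on $\R^2$. The corresponding function on
$\R^3$ is smooth and satisfies the hypotheses with the same $e_i$. Its
measure is $\nu*\rho$. Hence $\nu*\rho$ is a probability measure with
finite first moments, and so is $\nu$. Formula (\ref{eq:wdz}) follows on
shrinking the support of $\rho$ to the origin.

Finally, (\ref{eq:wdz}) implies that $S(s,t)=\Pr(X>s,Y>t)$ almost
everywhere. This gives the uniqueness.
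\end{proof}

\begin{proof}[Proof of Theorem \ref{th:joint}]
Let $F(a)$ be the left side of (\ref{eq:joint}). It is finite by Theorem
A. The envelope is concave in $a$, and $E$ is concave and non-decreasing,
so $F$ is concave. The first hypothesis of Lemma \ref{lem:wdz} is clear.
If $a_1,a_2\ge a_0+c$, then
\[
E\big(P(u_0,P(u_1,u_2)+c)\big)\le F(a)-a_0\le E(u_0).
\]
By (\ref{eq:lim}) and symmetry, the second hypothesis holds with
$e_i=E(u_i)$.

Choose smooth functions $f_j^k$ decreasing to $u_j$ as $k\to\infty$. The
envelopes $P(\min_j(f^k_j+a_j))$ decrease to $P(u_0+a_0,u_1+a_1,u_2+a_2)$.
Their energies are $1$-Lipschitz in $a$ and converge to $F(a)$, so the
convergence is locally uniform. Proposition \ref{prop:third} now gives
the third hypothesis. Realize the pair $(X,Y)$ of Lemma \ref{lem:wdz} on
$(0,1)$, and put $\xi_0=E(u_0)$, $\xi_1=\xi_0+X$, $\xi_2=\xi_0+Y$.
\end{proof}

\section{$\cE^1$ has flat comparison triangles}

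In this section we show that the functions of Theorem \ref{th:joint}
satisfy Theorem \ref{th:main}. We write $\nu_{u_0;u_1,u_2}$ for the joint
law of $(\xi_1-\xi_0,\xi_2-\xi_0)$.

\subsection{The three sides}

\begin{lem}\label{lem:mu}
In Theorem \ref{th:joint}, we have $\int_0^1\xi_i=E(u_i)$, and the law of
$\xi_j-\xi_i$ is $\mu_{u_i,u_j}$. In particular, spectral measures exist.
If $u,v\in\cE^p$, then $d_p(u,v)^p=\int|\lambda|^p\,d\mu_{u,v}$.
\end{lem}

\begin{proof}
Let one of the variables in (\ref{eq:joint}) tend to $+\infty$. By
(\ref{eq:lim}) and monotone convergence,
\[
E(P(u_i+a_i,u_j+a_j))=\int_0^1\min(\xi_i+a_i,\xi_j+a_j).
\]
Doing this once more gives $E(u_i)=\int_0^1\xi_i$. Then (\ref{eq:d1})
becomes $d_1(u_i+\tau,u_j)=\int_0^1|\xi_j-\xi_i-\tau|$, which is
(\ref{eq:mu}).

Suppose that $u,v\in\cH$ are joined by the geodesic $\gamma_t$. The
geodesic from $u+\tau$ to $v$ is $\gamma_t+(1-t)\tau$. Part 5 of Theorem
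A with $p=1$ shows that $\mu_{u,v}$ is the law of $\dot\gamma_0$ under
$\omega_u^n$. The formula for $d_p$ on $\cH$ follows.

Let $\mathcal W_p$ be the Wasserstein distance. For $u,v,w\in\cH$, the
measure $\nu_{u;v,w}$ is a coupling of $\mu_{u,v}$ and $\mu_{u,w}$, and it
gives $\mathcal W_p(\mu_{u,v},\mu_{u,w})\le d_p(v,w)$. By reflection,
$\mathcal W_p(\mu_{v,u},\mu_{w,u})\le d_p(v,w)$ as well. Now let
$u_k,v_k\in\cH$ decrease to $u,v\in\cE^p$. The measures $\mu_{u_k,v_k}$
form a Cauchy sequence for the complete metric $\mathcal W_p$. Passing to
the limit in (\ref{eq:mu}) identifies their limit as $\mu_{u,v}$. Their
$p$-th moments converge, and $d_p(u_k,v_k)\to d_p(u,v)$.
\end{proof}

\subsection{The joint law is monotone along geodesics}

The next lemma takes the place of the Jacobi field estimate of \cite{CC}.
It is an analogue of the monotonicity of comparison angles.

\begin{lem}\label{lem:mono}
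Let $u,v,w\in\cE^1$, and let $v_s$ and $w_t$ be the geodesics from $u$ to
$v$ and from $u$ to $w$. Fix $0<s,t\le1$. Let $(X,Y)$ have law
$\nu_{u;v,w}$ and let $(X',Y')$ have law $\nu_{u;v_s,w_t}$. Then
\begin{equation}\label{eq:mono}
\Pr(X'\ge x,\,Y'\ge y)\ge\Pr(sX\ge x,\,tY\ge y)\qquad(x,y\in\R).
\end{equation}
Moreover, $X'$ has the law of $sX$, and $Y'$ has the law of $tY$.
\end{lem}

\begin{proof}
For $\psi\in\cE^1$ and $\epsilon>0$, put
\[
R_\epsilon(\psi)=\frac{E(\psi)-E(P(u-\epsilon,\psi))}{\epsilon}.
\]
By (\ref{eq:contr}), $R_\epsilon$ is non-decreasing in $\psi$. Consider
\[
\psi=P(u,v-x,w-y),\qquad\psi'=P(u,v_s-sx,w_t-ty).
\]
By (\ref{eq:sub}), $\psi\le P(u,v-x)\le v_s-sx$. In the same way
$\psi\le w_t-ty$. Thus $\psi\le\psi'$, and
$R_\epsilon(\psi)\le R_\epsilon(\psi')$.

Let $Z=\min(X-x,Y-y)$. Since $P(u-\epsilon,\psi)=P(u-\epsilon,v-x,w-y)$,
Theorem \ref{th:joint} gives
\[
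R_\epsilon(\psi)=\Ex\,\frac{\min(0,Z)-\min(-\epsilon,Z)}{\epsilon}.
\]
The integrand lies in $[0,1]$. It equals $1$ if $Z\ge0$, and $0$ if
$Z\le-\epsilon$. Hence $R_\epsilon(\psi)\to\Pr(X\ge x,Y\ge y)$ as
$\epsilon\to0$. Likewise $R_\epsilon(\psi')\to\Pr(X'\ge sx,Y'\ge ty)$.
Replacing $(x,y)$ by $(x/s,y/t)$, we obtain (\ref{eq:mono}).

Letting $y\to-\infty$ gives $\Pr(X'\ge x)\ge\Pr(sX\ge x)$ for all $x$.
Since $E$ is affine along geodesics, Lemma \ref{lem:mu} gives
\[
\Ex X'=E(v_s)-E(u)=s\,(E(v)-E(u))=\Ex(sX).
\]
The difference of the two tail functions is non-negative, left continuous
and has integral zero. So it vanishes. The same argument applies to $Y'$.
\end{proof}

\subsection{Proof of Theorem \ref{th:main}}

\begin{proof}
Formula (\ref{eq:joint}) is symmetric in the indices, so we may relabel
the vertices freely.

For part 1, let $v_s$ be the geodesic from $u_0$ to $u_1$, and let
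$X=\xi_1-\xi_0$. Apply Lemma \ref{lem:mono} with $u=u_0$ and $v=w=u_1$.
Here $Y=X$ almost surely, because $\mu_{u_1,u_1}=\delta_0$. The last
assertion of that lemma and Lemma \ref{lem:mu} show that $\mu_{u_0,v_t}$
is the law of $tX$. This settles the case where one of the points is
$u_0$. For $s,t>0$, inequality (\ref{eq:mono}) reads
\[
\Pr(X'\ge x,\,Y'\ge y)\ge\min\big(\Pr(X'\ge x),\Pr(Y'\ge y)\big).
\]
The opposite inequality is trivial, so equality holds in (\ref{eq:mono}).
Thus $(X',Y')$ has the law of $(sX,tX)$. By Lemma \ref{lem:mu},
$\mu_{v_s,v_t}$ is the law of $Y'-X'$, and hence of $(t-s)X$.

For part 2, it remains to treat $A=v_s$ on the side from $u_0$ to $u_1$
and $B=w_t$ on the side from $u_0$ to $u_2$, with $s,t>0$. We use the
classical passage from an inequality such as (\ref{eq:mono}) to the convex
order (cf.\ \cite{Tc}). Take $X=\xi_1-\xi_0$ and $Y=\xi_2-\xi_0$ in Lemma
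\ref{lem:mono}, and put
\[
Z=tY-sX=\bar B-\bar A,\qquad Z'=Y'-X'.
\]
Then $Z'$ has law $\mu_{A,B}$, and $\Ex Z'=\Ex Z$. By (\ref{eq:mono}), for
all $r,\tau\in\R$,
\[
\Pr\big(\min(X'+\tau,Y')\ge r\big)\ge\Pr\big(\min(sX+\tau,tY)\ge r\big).
\]
Therefore $\Ex\min(X'+\tau,Y')\ge\Ex\min(sX+\tau,tY)$. Subtracting both
sides from $\Ex Y'=\Ex(tY)$ gives the first of the inequalities
\begin{equation}\label{eq:stop}
\Ex(Z'-\tau)_+\le\Ex(Z-\tau)_+,\qquad\Ex(\tau-Z')_+\le\Ex(\tau-Z)_+ .
\end{equation}
The second follows because the means are equal. A convex function
$\chi(\lambda)$ is the sum of an affine function and
\begin{equation}\label{eq:rep}
\int_{[0,\infty)}(\lambda-\tau)_+\,\chi''(d\tau)
+\int_{(-\infty,0)}(\tau-\lambda)_+\,\chi''(d\tau).
\end{equation}
By Tonelli's theorem and (\ref{eq:stop}), $\Ex\chi(Z')\le\Ex\chi(Z)$.

Part 3 follows from parts 1 and 2 and Lemma \ref{lem:mu}, with
$\chi(\lambda)=|\lambda|^p$. The $\xi_i$ are in $L^p$ because their
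differences are, and one of them is constant.
\end{proof}

\section{The sides of a closed polygon}

In this section we prove Theorem \ref{th:polygon}. For its second part we
need configurations in $\cH$ which are nearly flat and have a prescribed
shape. In the presence of an ample line bundle, Reboulet and Witt
Nystr\"om \cite{RW} have constructed infinite dimensional flats. The
following approximate construction works in any K\"ahler class.

\begin{lem}\label{lem:real}
Let $\xi_0,\dots,\xi_{m-1}$ be measurable functions on $(0,1)$ which take
finitely many values. There are $u_i^L\in\cH$, $L=2,3,\dots$, such that for
all $i,j$ the measures $\mu_{u_i^L,u_j^L}$ converge weakly to the law of
$\xi_j-\xi_i$ as $L\to\infty$.
\end{lem}

\begin{proof}
Suppose that the vector $(\xi_i)_i$ takes the value $(c_i^k)_i$ with
probability $r_k$, for $1\le k\le N$. Choose disjoint coordinate unit
balls $U_1,\dots,U_N$ in $V$. Let $\ell_k=\delta\kappa_k\log|z|$ on $U_k$,
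extended by zero, where $\kappa_k\ge0$ is a cut-off function equal to $1$
near the center. For a small fixed $\delta>0$, each $\ell_k$ is
$\omega$-psh. Put
\[
\eta_k=\min(-\ell_k/L,\,1).
\]
These functions are continuous, take values in $[0,1]$ and have disjoint
supports. Each $\eta_k$ equals $1$ near the center of $U_k$, and
$-L\eta_k$ is $\omega$-psh.

Let $\sigma_k$ be a smooth probability measure supported in
$\{\eta_k=1\}$. By Yau's theorem \cite{Yau}, there is $w\in\cH$ with
\[
\omega_w^n=L^{-1}\omega^n+(1-L^{-1})\sum_kr_k\sigma_k,\qquad E(w)=0 .
\]
Then $|\int_V\eta_k\,\omega_w^n-r_k|\le1/L$. For a bounded $\omega$-psh
function $\varphi$, integration by parts gives
\begin{align}
\Big|\int_V\eta_k\,(\omega_\varphi^n-\omega_w^n)\Big|
&=\Big|\sum_{j=0}^{n-1}\int_V(\varphi-w)\,dd^c\eta_k\wedge
\omega_\varphi^j\wedge\omega_w^{n-1-j}\Big|\nonumber\\
&\le\frac{2n}L\sup_V|\varphi-w|,\label{eq:mass}
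\end{align}
because $L\,dd^c\eta_k=\omega-\omega_{-L\eta_k}$ is a difference of two
positive currents in the class of $\omega$.

Define $f_i=\sum_kc_i^k\eta_k$ and $u_i=P(w+f_i)$. Fix a non-empty set $I$
of indices and real numbers $a_i$, $i\in I$. Put
\[
g=\min_{i\in I}(f_i+a_i),\qquad g_k=\min_{i\in I}(c_i^k+a_i),
\]
and let $\varphi=P(w+g)=P(\min_{i\in I}(u_i+a_i))$. With $C$ depending
only on the numbers $a_i$ and $c_i^k$, we have
\[
|\varphi-w|\le\sup|g|\le C,\qquad
\Big|g-\sum_kg_k\eta_k\Big|\le C\Big(1-\sum_k\eta_k\Big).
\]
For the second estimate, note that $|f_i-c_i^k|=|c_i^k|(1-\eta_k)$ on
$U_k$, and that all the $\eta_k$ vanish outside the balls. Together with
(\ref{eq:mass}), these estimates show that both $\int_Vg\,\omega_w^n$ and
$\int_Vg\,\omega_\varphi^n$ equal $\sum_kr_kg_k+O(1/L)$. By
(\ref{eq:orth}), $E(\varphi)$ lies between these two integrals. Thus
\[
E\big(P(\min_{i\in I}(u_i+a_i))\big)\longrightarrow
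\int_0^1\min_{i\in I}(\xi_i+a_i)\qquad(L\to\infty).
\]
Choose $u_i^L\in\cH$ with $d_1(u_i^L,u_i)\le1/L$. By (\ref{eq:d1}), for
every $\tau$,
\[
d_1(u_i^L+\tau,u_j^L)\longrightarrow\int_0^1|\xi_j-\xi_i-\tau| .
\]
These functions of $\tau$ are $1$-Lipschitz, so their second derivatives
converge as distributions. After division by two, the second derivatives
and their limit are probability measures. Hence the convergence is weak
convergence.
\end{proof}

\begin{proof}[Proof of Theorem \ref{th:polygon}]
We show by induction on $k$ that there are random variables
$\lambda_1,\dots,\lambda_k$, with laws $\mu_{u_{i-1},u_i}$, whose sum has
law $\mu_{u_0,u_k}$. The case $k=1$ is trivial. Lemma \ref{lem:mu}, applied
to $u_0,u_k,u_{k+1}$, gives a pair $(\sigma,\lambda)$ such that $\sigma$,
$\lambda$ and $\sigma+\lambda$ have laws $\mu_{u_0,u_k}$,
$\mu_{u_k,u_{k+1}}$ and $\mu_{u_0,u_{k+1}}$. Given
$\lambda_1,\dots,\lambda_k$, draw $\lambda_{k+1}$ from the conditional law
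of $\lambda$ given $\sigma=\lambda_1+\dots+\lambda_k$. This completes the
induction. Since $\mu_{u_0,u_0}=\delta_0$, part 1 follows.

The set of jointly mixable $m$-tuples is weakly closed. Indeed, if the
marginals converge, then the joint laws are tight, and any limit is
carried by the hyperplane $\sum\lambda_i=0$. Conversely, let
$\lambda_1,\dots,\lambda_m$ be functions on $(0,1)$ with sum zero. Put
$\xi_0=0$ and $\xi_i=\lambda_1+\dots+\lambda_i$ for $1\le i<m$.
Approximate the $\xi_i$ pointwise by functions with finitely many values,
and apply Lemma \ref{lem:real}. This proves part 2.
\end{proof}

\section{Further corollaries, remarks and the case of big classes}

\begin{cor}\label{cor:transfer}
Fix $0\le t\le1$. Let $\chi$ be convex, and let $\alpha_0,\alpha_1,\alpha_2$
be Borel functions such that
\[
\chi((1-t)x+ty)\le\alpha_0(x)+\alpha_1(y)+\alpha_2(y-x)\qquad(x,y\in\R).
\]
Then for $u\in\cE^1$ and any geodesic $v_t$ in $\cE^1$,
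\[
\int\chi\,d\mu_{u,v_t}\le\int\alpha_0\,d\mu_{u,v_0}
+\int\alpha_1\,d\mu_{u,v_1}+\int\alpha_2\,d\mu_{v_0,v_1},
\]
provided the integrals on the right converge absolutely.
\end{cor}

\begin{proof}
Apply Theorem \ref{th:main} to $u,v_0,v_1$, and integrate the hypothesis
with $x=\xi_1-\xi_0$ and $y=\xi_2-\xi_0$.
\end{proof}

The hypothesis is the special case of the conclusion in which all the
potentials are constant. So an inequality of this form holds in $\cH$ if
and only if it holds on the real line, with no convexity or monotonicity
condition on the $\alpha_i$. For example, put $\sigma=t(1-t)$. If $y-x=1$
and $z=(1-t)x+ty$, then
\[
(1-t)x^4+ty^4-z^4=\sigma\big(6z^2+4(1-2t)z+1-3\sigma\big),
\]
and the minimum of the right side is $\sigma(1-\sigma)/3$. Hence, in
$\cE^4$,
\[
d_4(u,v_t)^4\le(1-t)\,d_4(u,v_0)^4+t\,d_4(u,v_1)^4
-\tfrac13\sigma(1-\sigma)\,d_4(v_0,v_1)^4 .
\]
This coefficient is optimal. It is larger than the coefficient $\sigma^2$
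stated in \cite{DL} whenever $0<t<1$ and $t\ne\frac12$.

\begin{cor}
Let $u,v_0,v_1\in\cE^2$, and suppose that equality holds in (\ref{eq:cc})
for one value $0<t<1$. Then $\mu_{A,B}$ is the law of $\bar B-\bar A$ for
all points $A,B$ of the triangle. Thus a triangle which is flat for $d_2$
is flat for every weight.
\end{cor}

\begin{proof}
The $\xi_i$ span a Euclidean comparison triangle in $L^2$. The flat
triangle lemma for CAT(0) spaces \cite[II.2.9--2.10]{BH} says that if the
comparison inequality is an equality for a vertex and an interior point of
the opposite side, then it is an equality for all pairs. (If $v_0=v_1$,
this conclusion is trivial.) So $\Ex Z'^2=\Ex Z^2$ in the proof of Theorem
\ref{th:main}. By (\ref{eq:rep}) with $\chi(\lambda)=\lambda^2$, equality
holds in (\ref{eq:stop}) for almost every $\tau$. Hence $Z$ and $Z'$ have
the same law.
\end{proof}

\begin{rem}\label{rem:matrix}
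The positive Hermitian forms of determinant one on $\mathbb C^2$ make up
hyperbolic $3$-space. The logarithms of the relative eigenvalues of two
such forms are $\pm r$, where $r$ is their suitably normalized distance.
In an equilateral triangle with $r=1$, each side has spectral measure
$\frac12(\delta_{-1}+\delta_1)$. Three numbers equal to $\pm1$ cannot have
sum zero. So part 1 of Theorem \ref{th:main} fails for Hermitian forms,
and it is not the limit under quantization of the same statement for
matrices. A commutative model of a different kind, for the linear span of
two Hermitian matrices, is Hein\"avaara's tracial joint spectral measure
\cite{He}.
\end{rem}

\begin{rem}\label{rem:four}
On $V=\mathbb P^1$, the Fubini--Study potentials of these Hermitian forms
give a totally geodesic copy of hyperbolic $3$-space in $(\cH,d_2)$, up to
scale. Take three points of it which are not on one geodesic, together
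with the midpoint of one side. If (\ref{eq:joint}) extended to these four
potentials, then by the proof of Lemma \ref{lem:mu} they would embed
isometrically in $L^2$. Then (\ref{eq:cc}) would be an equality, which it
is not in hyperbolic space. So the number three in Theorem \ref{th:joint}
cannot be increased.
\end{rem}

Finally, we remove the assumption that the class is K\"ahler. Let $\theta$
be a smooth closed real $(1,1)$-form on $V$ whose class is big, scaled to
have volume one. The energy $E_\theta$, the envelope $P_\theta$, the space
$\cE^1(V,\theta)$, its distance $d_1$ and its geodesics are defined in
\cite{BEGZ,DDL1}. Parts 1--4 of Theorem A, with $p=1$, hold in this setting
\cite{BEGZ,BBGZ,DDL1}, with three changes. Monge--Amp\`ere measures are
non-pluripolar products, ``bounded'' means ``with minimal singularities'',
and $\cH$ is replaced by $\{P_\theta(f):f\in C^\infty(V)\}$. We define
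spectral measures by (\ref{eq:mu}).

\begin{theo}
Theorem \ref{th:joint}, parts 1 and 2 of Theorem \ref{th:main}, and part 1
of Theorem \ref{th:polygon} hold in $\cE^1(V,\theta)$.
\end{theo}

\begin{proof}
These statements were deduced from Proposition \ref{prop:third} and parts
1--4 of Theorem A. So it suffices to extend Proposition \ref{prop:third}.
Like Gupta \cite{Gu}, we approximate on modifications of $V$. We use two
known facts.

The first is Fujita approximation \cite{Bo}. For each $\epsilon>0$ there
are a modification $\pi:V'\to V$, a K\"ahler form $\omega'$ on $V'$ and an
effective real divisor $D$, such that $\pi^*\theta$ is cohomologous to
$\omega'+[D]$ and $\int_{V'}\omega'^n\ge1-\epsilon$. The second
\cite{DDL2} is that $\theta$-psh functions $\varphi\le\tilde\varphi$
satisfy $\theta_\varphi^n\le\theta_{\tilde\varphi}^n$ on the set
$\{\varphi=\tilde\varphi\}$.

Write $\pi^*\theta+dd^c\psi=\omega'+[D]$. The function $\psi$ is smooth
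off $D$ and tends to $-\infty$ along $D$. Let $P'$ and $E'$ be the
envelope and the energy of $\omega'$, without normalizing the volume. Fix
$K>0$. The $\omega'$-psh functions $\varphi'$ with $\varphi'+\psi\le K$
have integrals bounded above, so they have a common upper bound $M_0$. Fix
$M>M_0+K$. For continuous $f$ on $V$, put
\[
Q(f)=P'\big(f\circ\pi-\max(\psi,-M)\big).
\]
The obstacle in this formula is continuous.

Suppose that $|f|\le K$. The function $Q(f)+\psi$ is $\pi^*\theta$-psh and
lies below $f\circ\pi$. So it equals $\varphi\circ\pi$ for a $\theta$-psh
function $\varphi\le P_\theta(f)$, and $Q(f)\le M_0$. Where $\psi\le-M$,
the obstacle exceeds $M_0$. Hence the measure $(\omega'+dd^cQ(f))^n$ is
carried by $\{Q(f)+\psi=f\circ\pi\}$. Its push-forward is
$\theta_\varphi^n$, since the two measures agree off an analytic set which
neither of them charges. Thus $\theta_\varphi^n$ is carried by
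$\{\varphi=f\}\subset\{\varphi=P_\theta(f)\}$. By the second fact,
\begin{equation}\label{eq:fujita}
\pi_*(\omega'+dd^cQ(f))^n\le\theta^n_{P_\theta(f)},
\end{equation}
and the masses of the two sides differ by at most $\epsilon$.

By (\ref{eq:orth}), the function $t\mapsto E_\theta(P_\theta(tf))$ is
concave, with supergradient $\int_Vf\,\theta^n_{P_\theta(tf)}$. Likewise
$t\mapsto E'(Q(tf))$ is concave, with supergradient
$\int_{V'}f\circ\pi\,(\omega'+dd^cQ(tf))^n$. Integrate over $0\le t\le1$
and use (\ref{eq:fujita}) for $tf$. This gives
\[
\big|E_\theta(P_\theta(f))-E'(Q(f))-c\big|\le\epsilon K,
\qquad c=E_\theta(P_\theta(0))-E'(Q(0)).
\]
Now take $f=\min_j(f_j+a_j)$, where the $f_j$ are smooth and $a$ ranges
over a bounded open set, and choose $K$ accordingly. We have
\[
Q(f)=P'\big(Q(f_0)+a_0,\,Q(f_1)+a_1,\,Q(f_2)+a_2\big).
\]
By the K\"ahler case (Section 2.4, after rescaling $\omega'$),
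$\p_0\p_1\p_2E'(Q(f))\ge0$. Letting $\epsilon\to0$, we obtain
$\p_0\p_1\p_2E_\theta(P_\theta(f))\ge0$.
\end{proof}

\end{document}
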